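\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\SK}{\Sigma_{\mathrm{K}}}

\title[The probability of many real solutions]{The probability of many solutions being real\\ for Kostlan--Shub--Smale systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the number $\cN$ of real solutions of $m$ independent Kostlan equations of degree $d$ in $m$ unknowns. For every fixed $m$ and every $\alpha\in[0,1]$, we prove that
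\[
\lim_{d\to\infty}\frac{1}{d^{m+1}}\log \Prob(\cN\ge \alpha d^m)=-\frac{1}{2\,(m-1)!}\int_0^{\alpha^{1/m}}t^m\artanh t\,dt .
\]
The case $\alpha=1$ gives the probability that all $d^m$ solutions are real. We also find the limiting distribution of the complex solutions on this event, which leaves an explicit tube around $\RP^m$ empty. The upper bound rests on a negative moment inequality for the multivariate resultant, with asymptotically optimal exponent $1/m!$. For the lower bound, we perturb random hyperplane arrangements.
\end{abstract}

\maketitle

\section{Introduction and Main results}

The number of complex solutions of a generic polynomial system is fixed by B\'ezout's theorem, whereas the number of real solutions depends on the coefficients. When the coefficients are random, this number is a counting statistic, and its study falls into three stages.
\begin{itemize}
\item \textit{How many real solutions should one expect?} This is answered by the mean, the variance and a law of large numbers.
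\smallskip
\item \textit{How is the count distributed near its mean?} Here one looks for a central limit theorem.
\smallskip
\item \textit{How unlikely is an exceptional count?} This asks for the speed and the rate function of a large deviation principle.
\end{itemize}
For the standard Gaussian model the first two stages are well understood. This paper concerns the third.

We begin with the model. Fix $m\ge1$, and let $V_d$ be the space of real forms of degree $d$ in $z=(z_0,\dots,z_m)$. Its dimension is $N=\binom{d+m}{m}$. A \emph{Kostlan form} is
\begin{equation}\label{eq:kostlan}
\sum_{|\beta|=d}\xi_\beta\binom{d}{\beta}^{1/2}z^\beta ,
\end{equation}
where the $\xi_\beta$ are independent standard real Gaussians. A \emph{Kostlan--Shub--Smale system} $P=(P_1,\dots,P_m)$ consists of $m$ independent Kostlan forms. Almost surely, it has $d^m$ distinct solutions $x_1,\dots,x_{d^m}$ in $\CP^m$. We write $\cN$ for the number of those lying in $\RP^m$, and we let $d\to\infty$.

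Let us review what is known. Kostlan \cite{Ko93} and Shub and Smale \cite{SS93} proved that $\E\cN=d^{m/2}$. The variance is also of order $d^{m/2}$ \cite{Da15,AADL18,LP19}, so that $\cN/d^{m/2}\to1$ in probability. The fluctuations are asymptotically Gaussian, see \cite{Da15,AL21} for $m=1$ and \cite{AADL21} for general $m$.

Much less is known about the right tail, where $\cN$ is comparable to the B\'ezout number $d^m$. For $m=1$, Gayet and Welschinger \cite{GW11} showed that $\Prob(\cN\ge\alpha d)$ is exponentially small in $d$. Diatta and Lerario \cite{DL22} introduced a low degree approximation of Kostlan forms, which Breiding, Keneshlou and Lerario \cite{BKL22} extended to systems. It gives
\begin{equation}\label{eq:known}
\Prob(\cN\ge\alpha d^m)\le Ce^{-cd}
\end{equation}
for every $m$ and $\alpha>0$. Ancona \cite{An21} obtained rarefaction results for nearly maximal complete intersections in general real varieties. In one variable there is also a large deviation principle at speed $d^2$ for the empirical measure of the complex roots, due to Zeitouni and Zelditch \cite{ZZ10} for complex coefficients and to Butez \cite{Bu16} for real ones. Its proof uses the explicit joint density of the roots. This route is closed for $m\ge2$, because the $d^m$ solutions cannot be prescribed freely. For $m\ge2$, we know of no published improvement on the order of the exponent in \eqref{eq:known}.

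Our first result determines both the true order and the constant. Define
\begin{equation}\label{eq:rate}
I_m(\alpha):=\frac{1}{2\,(m-1)!}\int_0^{\alpha^{1/m}}t^m\artanh t\,dt,\qquad \alpha\in[0,1].
\end{equation}

\begin{theorem}[\textbf{The probability of having many real solutions}]\label{thm:main}
Let $m\ge1$. There is a constant $C=C(m)$ such that, for all sufficiently large $d$ and all $\alpha\in[0,1]$,
\begin{equation}\label{eq:main}
-C\,d^{m+\frac12}\sqrt{\log d}\;\le\;\log\Prob(\cN\ge\alpha d^m)+I_m(\alpha)\,d^{m+1}\;\le\;C\,d^m\log d .
\end{equation}
\end{theorem}

The function $I_m$ is continuous and strictly increasing, with $I_m(0)=0$. Hence $\cN/d^m$ satisfies a large deviation principle on $[0,1]$ with speed $d^{m+1}$ and rate function $I_m$. The probability that all solutions are real is $\exp(-(I_m(1)+o(1))d^{m+1})$, where
\[
I_1(1)=\frac14,\qquad I_2(1)=\frac{1+2\log2}{12},\qquad I_3(1)=\frac1{12}.
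\]
Since \eqref{eq:main} is uniform in $\alpha$, it also gives
\[
\log\Prob(\cN\ge k)\sim-\frac{1}{2(m+2)(m-1)!}\,\frac{k^{1+2/m}}{d}
\]
whenever $k=o(d^m)$ and $k^{1+2/m}\gg d^{m+3/2}\sqrt{\log d}$. We do not treat smaller $k$, nor systems of unequal degrees.

The Gaussian assumption is inessential in Theorem~\ref{thm:main}. Suppose that the $\xi_\beta$ are i.i.d.\ with a bounded density which is bounded below near $0$, and that $\Prob(|\xi_\beta|>t)\le e^{-t^c}$ for large $t$. The event in \eqref{eq:main} is a cone in $\R^{mN}$. If $v$ is the volume of its intersection with $[-1,1]^{mN}$, then its probability lies between $C^{-mN}v$ and $(CR)^{mN}v+mNe^{-R^c}$ for all large $R$. The Gaussian law satisfies the same bounds. Taking $R$ to be a large power of $d$, we see that \eqref{eq:main} persists, with a constant depending on the law.

\medskip

Our next result describes the solutions on the rare event. Throughout, points of $\CP^m$ are represented by unit vectors. Put
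\begin{equation}\label{eq:pq}
q(z):=z_0^2+\dots+z_m^2,\qquad p(z):=\sqrt{1-|q(z)|^2}\in[0,1].
\end{equation}
Then $p=\sin2\theta$, where $\theta\in[0,\pi/4]$ is the Fubini--Study distance to $\RP^m$. Let $\nu$ and $\sigma$ be the uniform probability measures on $\CP^m$ and $\RP^m$, and set
\[
\mu_P:=\frac1{d^m}\sum_{j=1}^{d^m}\delta_{x_j},\qquad \mu_\alpha:=\alpha\,\sigma+\mathbf 1_{\{p\ge\alpha^{1/m}\}}\,\nu .
\]

\begin{theorem}[\textbf{Conditional distribution of the solutions}]\label{thm:shape}
Let $\alpha\in[0,1]$ and $\epsilon>0$, and let $f:\CP^m\to\R$ be continuous. There is $c>0$ such that, for all sufficiently large $d$,
\[
\Prob\Big(\Big|\int f\,d\mu_P-\int f\,d\mu_\alpha\Big|>\epsilon\;\Big|\;\cN\ge\alpha d^m\Big)\le e^{-cd^{m+1}} .
\]
\end{theorem}

The tube $\{p<\alpha^{1/m}\}$ has $\nu$-measure $\alpha$. Thus, in the limit, all the mass of this tube collapses onto the real locus, and the mass outside is undisturbed. Empty regions produced by conditioning are familiar in one complex dimension, see \cite{GN19} for the Gaussian entire function and \cite{MPTW16} for real Ginibre matrices with many real eigenvalues.

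The main tool for both theorems takes the place of the missing joint density.

\begin{theorem}[\textbf{Negative moments of the resultant}]\label{thm:res}
Let $G_0,\dots,G_m\in V_d$ have independent standard Gaussian coefficients in the monomial basis. For $0<t<1$, we have
\[
\E\,|\Res(G_0,\dots,G_m)|^{-t/m!}\le\Big(\frac{2}{1-t}\Big)^{(m+1)d^m/m!}.
\]
\end{theorem}

By homogeneity in $G_0$, the negative moment of order $s$ is infinite when $s\ge N/d^m$. As $N/d^m\to1/m!$, the exponent is asymptotically optimal. This optimality is what yields the exact constant in Theorem~\ref{thm:main}.

\subsection*{Organisation of the paper}
Section~\ref{sec:prelim} collects facts on resultants and spherical harmonics. Theorem~\ref{thm:res} is proved in Section~\ref{sec:res}. The upper and lower bounds of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}, respectively, and Theorem~\ref{thm:shape} in Section~\ref{sec:shape}. Unless stated otherwise, the constants $c$, $C$ and those implicit in $O(\cdot)$ depend only on $m$.

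\section{Algebraic structure and harmonic expansion of the Kostlan ensemble}\label{sec:prelim}

\subsection{Resultants}
Let $F_0,\dots,F_r$ be forms of positive degrees $d_0,\dots,d_r$ in $z_0,\dots,z_r$. We write $F^\circ$ for the restriction of a form $F$ to $z_r=0$. We use the following classical facts, see \cite[Chapter 3]{CLO05} and \cite{Jo91}.
\begin{itemize}
\item[(R1)] $\Res(F_0,\dots,F_r)$ is a nonzero polynomial in the coefficients, homogeneous of degree $\prod_{j\ne i}d_j$ in those of $F_i$. It vanishes exactly when the forms have a common zero in $\CP^r$. Its modulus is unchanged by permutations of the forms and by unitary changes of variables. For $r=0$, we have $\Res(cz_0^{d_0})=c$.
\item[(R2)] The resultant is multiplicative in each argument, and
\[
|\Res(z_r,F_1,\dots,F_r)|=|\Res(F_1^\circ,\dots,F_r^\circ)|.
\]
\item[(R3)] (Poisson formula.) Suppose that $F=(F_1,\dots,F_r)$ has finitely many common zeros, represented by unit vectors $y_1,\dots,y_{d_1\cdots d_r}$ listed with multiplicity. There is a real number $h(F)$ such that, for every $F_0$ of any degree $d_0$,
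\[
|\Res(F_0,F)|=e^{d_0h(F)}\prod_j|F_0(y_j)| .
\]
If there are infinitely many common zeros, then $\Res(F_0,F)=0$ for all $F_0$.
\end{itemize}

\subsection{Distance to the real locus}
Define, for $t,a\in[0,1]$,
\begin{equation}\label{eq:gJ}
g(t):=\frac{(1+t)\log(1+t)+(1-t)\log(1-t)}{4},\qquad J(a):=\int_0^at^mg'(t)\,dt .
\end{equation}
Then
\begin{equation}\label{eq:gid}
g'(t)=\tfrac12\artanh t,\qquad g(t)-tg'(t)=\tfrac14\log(1-t^2),\qquad I_m(a^m)=\frac{m}{m!}J(a).
\end{equation}
Up to a phase, every unit vector has the form $z=u\cos\theta+iv\sin\theta$, with $u,v$ real orthonormal and $\theta\in[0,\pi/4]$. Here $|q|=\cos2\theta$ and $p=\sin2\theta$. If $p<1$, this can be rewritten as
\begin{equation}\label{eq:polar}
z=|q|^{1/2}(u\cosh\varrho+iv\sinh\varrho),\qquad \varrho=g'(p),\qquad |q|e^{2\varrho}=1+p .
\end{equation}
We also have
\begin{equation}\label{eq:tube}
\nu\{p\le t\}=t^m .
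\end{equation}
Indeed, $\nu$ is the law of $[x+iy]$ for independent standard Gaussian vectors $x,y\in\R^{m+1}$. The eigenvalues of their Gram matrix have the Wishart density, proportional to $(\lambda_1\lambda_2)^{(m-2)/2}|\lambda_1-\lambda_2|e^{-(\lambda_1+\lambda_2)/2}$. Since $|q|=|\lambda_1-\lambda_2|/(\lambda_1+\lambda_2)$, the law of $|q|$ is proportional to $(1-t^2)^{(m-2)/2}t\,dt$. This is \eqref{eq:tube}.

\subsection{Harmonic expansion}
In the sequel, $\ell$ runs over the integers with $0\le\ell\le d$ and $\ell\equiv d\pmod 2$. Let $(Y_{\ell j})_{1\le j\le N_\ell}$ be a basis of the real harmonic forms of degree $\ell$, orthonormal for the uniform probability measure on $S^m$. The forms $q^{(d-\ell)/2}Y_{\ell j}$ are a basis of $V_d$, and $\sum_jY_{\ell j}^2=N_\ell$ on $S^m$. In particular, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:sup}
\sup_{S^m}F^2\le N\int_{S^m}F^2\qquad\text{for } F\in V_n,\ n\le d .
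\end{equation}
A Kostlan form has covariance $\langle x,y\rangle^d$ on $S^m$. By the Funk--Hecke formula, it can therefore be written as
\begin{equation}\label{eq:harm}
\sum_{\ell,j}w_\ell\,\xi_{\ell j}\,q^{(d-\ell)/2}Y_{\ell j},\qquad w_\ell^2=\frac{d!\,\Gamma(\frac{m+1}2)}{2^d\,(\frac{d-\ell}2)!\,\Gamma(\frac{d+\ell+m+1}2)},
\end{equation}
with independent standard Gaussians $\xi_{\ell j}$. This expansion is also the starting point of \cite{FLL15,DL22}. The weights $w_\ell$ decrease in $\ell$, and Stirling's formula gives, uniformly in $\ell$,
\begin{equation}\label{eq:w}
\log w_\ell=-d\,g(\ell/d)+O(\log d).
\end{equation}
Moreover, $\sum_{\ell\le td}N_\ell=(td)^m/m!+O(d^{m-1})$ uniformly in $t\in[0,1]$. Integrating this against $g'(t)\,dt$ over $[0,a]$, we obtain
\begin{equation}\label{eq:sum}
\sum_\ell N_\ell\,\big(g(a)-g(\ell/d)\big)_+=\frac{d^m}{m!}J(a)+O(d^{m-1}).
\end{equation}

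Finally, let $\SK$ be the covariance matrix of \eqref{eq:kostlan} in the monomial basis. It is diagonal with entries $\binom d\beta$. Put $H_r=1+\frac12+\dots+\frac1r$ and
\[
\mathfrak c:=\frac12\sum_{r=1}^mH_r=\frac{m+1}2\,(H_{m+1}-1).
\]
By Stirling's formula, $\log\binom d\beta=-\sum_i\beta_i\log(\beta_i/d)+O(\log d)$. There are $\binom{d-b+m-1}{m-1}$ indices $\beta$ with $\beta_0=b$, and
\[
\int_0^1(-t\log t)(1-t)^{m-1}\,dt=\frac{H_{m+1}-1}{m(m+1)}.
\]
Comparing the sum over $b$ with this integral, we find
\begin{equation}\label{eq:detK}
\frac{m+1}2\log\det\SK=\frac{\mathfrak c}{m!}\,d^{m+1}+O(d^m\log d).
\end{equation}

\section{Negative moments of the resultant}\label{sec:res}

In this section, we prove Theorem~\ref{thm:res}. The argument has two steps.
\begin{itemize}
\item The resultant is a product of linear forms in each argument. By Lemma~\ref{lem:centre}, deleting the part $F^\circ$ of one argument can only increase a negative moment. After the deletion, a resultant in fewer variables splits off.
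\smallskip
\item We repeat this for the arguments in cyclic order. Each coefficient then occurs in few of the factors, so that H\"older's inequality allows an induction on the dimension.
\end{itemize}
The first step is a real and quantitative counterpart of the semicontinuity of singularity exponents under degeneration \cite{DK01}. Factorisations of initial forms of resultants were studied by Sturmfels \cite{St94}. We need neither of these results. The following lemma is a form of Anderson's inequality \cite{An55}.

\begin{lemma}\label{lem:centre}
Let $X$ be a standard Gaussian vector in $\R^n$, let $L_1,\dots,L_k:\R^n\to\C$ be $\R$-linear, and let $b_1,\dots,b_k\in\C$. For $s>0$, we have
\[
\E\prod_{j}|L_j(X)+b_j|^{-s}\le\E\prod_{j}|L_j(X)|^{-s}.
\]
\end{lemma}
\begin{proof}
We have $|w|^{-s}=\Gamma(s/2)^{-1}\int_0^\infty e^{-u|w|^2}u^{s/2-1}du$. By Tonelli's theorem, it suffices to show that $\E e^{-\|AX+b\|^2}\le\E e^{-\|AX\|^2}$ for every real matrix $A$ and real vector $b$. If $Y$ is an independent standard Gaussian vector, then
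\[
\E e^{-\|AX+b\|^2}=\E e^{i\sqrt2\langle Y,AX+b\rangle}=\E\big[e^{i\sqrt2\langle Y,b\rangle}e^{-\|A^TY\|^2}\big].
\]
The last expression is largest at $b=0$.
\end{proof}

For a standard real Gaussian $\xi$ and $0<t<1$, put $\kappa(t):=\E|\xi|^{-t}$. Note that $\kappa(t)\le2/(1-t)$.

\begin{proposition}[\textbf{Resultants of nearly equal degrees}]\label{prop:res}
Let $r\ge0$ and $d_0\ge\dots\ge d_r\ge\max\{1,d_0-1\}$. Let $F_0,\dots,F_r$ be forms of these degrees in $r+1$ variables, with independent standard real Gaussian coefficients. Let $\Delta=\sum_i\prod_{j\ne i}d_j$ be the total degree of their resultant. Then
\[
\E\,|\Res(F_0,\dots,F_r)|^{-t/r!}\le\kappa(t)^{\Delta/r!}\qquad(0<t<1).
\]
\end{proposition}
\begin{proof}
For $r=0$ this is an equality. Let $r\ge1$, assume the result for $r-1$, and put $s=t/r!$ and $M=\sum_i(d_i-1)$. We extend the list of forms recursively by
\[
F_k=F_k^\circ+z_rF_{k+r+1},\qquad 0\le k\le M .
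\]
The degrees $d_k$ of the $F_k$ are nonincreasing, and $d_{k+r+1}=d_k-1$. Hence any $r+1$ consecutive degrees differ by at most one, and their sum drops by one at each step. It follows that $F_M,\dots,F_{M+r}$ are linear and that $F_{M+r+1}$ is a constant, which we call $\zeta$. For each $k\le M$, the coefficients of
\begin{equation}\label{eq:partition}
F_0^\circ,\dots,F_k^\circ,\quad F_{k+1},\dots,F_{k+r},\quad F_{k+r+1}
\end{equation}
form a partition of the original coefficients, so these forms are independent.

For $0\le k\le M$, define
\[
R_k:=|\Res(F_k,\dots,F_{k+r})|,\qquad T_k:=|\Res(F_{k+1}^\circ,\dots,F_{k+r}^\circ)|,
\]
and put $R_{M+1}:=|\zeta|$. By (R1) and (R2),
\begin{equation}\label{eq:split}
|\Res(z_rF_{k+r+1},F_{k+1},\dots,F_{k+r})|=T_kR_{k+1}.
\end{equation}
Condition on all the forms in \eqref{eq:partition} except the last. This fixes $T_0,\dots,T_k$. By (R3), $R_k$ is a fixed multiple of
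\[
\prod_j\big|F_k^\circ(y_j)+y_{j,r}F_{k+r+1}(y_j)\big| ,
\]
where the $y_j$ are the common zeros of $F_{k+1},\dots,F_{k+r}$ and $y_{j,r}$ is the last coordinate of $y_j$. Lemma~\ref{lem:centre} allows us to remove the shifts $F_k^\circ(y_j)$. In view of \eqref{eq:split}, this gives
\[
\E(T_0\cdots T_{k-1}R_k)^{-s}\le\E(T_0\cdots T_kR_{k+1})^{-s}.
\]
We iterate from $k=0$ to $k=M$. Since $\zeta$ is independent of the $T_k$, we obtain
\[
\E R_0^{-s}\le\E|\zeta|^{-s}\;\E\prod_{k=0}^MT_k^{-s}.
\]

By Jensen's inequality, $\E|\zeta|^{-s}\le\kappa(t)^{1/r!}$. The $T_k$ with $k$ in a given residue class modulo $r$ are independent. We apply H\"older's inequality to the $r$ classes, and then the induction hypothesis with $rs=t/(r-1)!$. This yields
\[
\E\prod_kT_k^{-s}\le\prod_k\big(\E\,T_k^{-rs}\big)^{1/r}\le\prod_k\kappa(t)^{\Delta_k/r!},
\]
where $\Delta_k$ is the total degree of the resultant defining $T_k$. Comparing total degrees in \eqref{eq:split} shows that $\Delta=1+\sum_k\Delta_k$, which closes the induction.
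\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Apply Proposition~\ref{prop:res} with $r=m$ and all degrees equal to $d$, so that $\Delta=(m+1)d^m$.
\end{proof}

\section{Right tail: upper bound}\label{sec:upper}

Throughout this section, $a=\alpha^{1/m}\in[0,1]$. We use two potentials on $\CP^m$. The first is
\begin{equation}\label{eq:chi}
\chi_a:=\tfrac12\log\max\big\{|q|,\sqrt{1-a^2}\big\}=\tfrac14\log\big(1-\min\{p,a\}^2\big).
\end{equation}
The second, $\psi_a$, is defined in \eqref{eq:psi} below. The proof runs as follows.
\begin{itemize}
\item Lemma~\ref{lem:height} bounds $h(P)+\sum_j\chi_a(x_j)$ from above, deterministically.
\smallskip
\item Theorem~\ref{thm:res} shows that $h(P)+\sum_j\psi_a(x_j)$ is rarely small. The term $h(P)$ cancels in the difference, which leads to the exponential moment bound of Proposition~\ref{prop:exp}.
\smallskip
\item The function $\chi_a-\psi_a$ is largest on $\RP^m$, so this bound controls $\cN$.
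\end{itemize}

\subsection{A bound on the height}
Let $\|P_i\|$ be the Euclidean norm of the vector $(\xi_\beta)$ in \eqref{eq:kostlan}. Then $|P_i(z)|\le\|P_i\|$ for unit vectors $z$. The next lemma is a version of the archimedean estimate in the arithmetic B\'ezout theorem \cite{BGS94}. We give a short Gaussian proof.

\begin{lemma}\label{lem:height}
Suppose that $P\in V_d^m$ has finitely many zeros $x_j$. Then
\[
h(P)+\sum_j\chi_a(x_j)\le d^m\Big(\mathfrak c+\int\chi_a\,d\nu\Big)+d^{m-1}\sum_{i=1}^m\big(1+\log\|P_i\|\big).
\]
\end{lemma}
\begin{proof}
Let $\Xi=(\Xi_1,\dots,\Xi_m)$ be a complex Kostlan system, defined as in \eqref{eq:kostlan} with standard complex Gaussians. Its law is unitarily invariant, so the mean empirical measure of its zeros is $\nu$. For a unit vector $z$, we have $\E\log|\Xi_i(z)|=-\gamma/2\in(-1,0)$, where $\gamma$ is Euler's constant.

We first show that $\E h(\Xi)\le\mathfrak c\,d^m$. Let $\eta_r$ denote this expectation in dimension $r$, with $\eta_0=0$. Take logarithms and expectations in
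\[
|\Res(z_r,\Xi_1,\dots,\Xi_r)|=|\Res(\Xi_1^\circ,\dots,\Xi_r^\circ)|,
\]
and apply (R3) to both sides. The mean of $\log|z_r|$ over $\CP^r$ is $-H_r/2$, and the $\Xi_i^\circ$ are again complex Kostlan forms. Hence
\[
\eta_r-\tfrac12d^rH_r=d\,\eta_{r-1}-\tfrac{\gamma}{2}d^{r-1}\le d\,\eta_{r-1},
\]
and the claim follows by induction.

Now let $F$ be a nonzero complex form of degree $k$. With the other arguments fixed, (R3) shows that $|\Res(F,P)|$ is a constant times a product of $kd^{m-1}$ values of $|P_i|$ at unit vectors. So $\log|\Res(F,P)|$ exceeds its average after replacing $P_i$ by $\Xi_i$ by at most $kd^{m-1}(1+\log\|P_i\|)$. We make this replacement for $i=1,\dots,m$, divide by $k$, and use (R3) on both sides. This gives
\begin{equation}\label{eq:heightF}
h(P)+\frac1k\sum_j\log|F(x_j)|\le d^m\Big(\mathfrak c+\frac1k\int\log|F|\,d\nu\Big)+d^{m-1}\sum_i\big(1+\log\|P_i\|\big).
\end{equation}
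Take $k=2n$ and $F=\zeta q^n+(1-a^2)^{n/2}\Theta$, where $\zeta$ is a standard complex Gaussian and $\Theta$ is an independent complex Kostlan form of degree $2n$. Then
\[
\E\log|F(z)|=\tfrac12\log\big(|q(z)|^{2n}+(1-a^2)^n\big)-\tfrac\gamma2=2n\,\chi_a(z)+O(1)
\]
uniformly in $z$. Average \eqref{eq:heightF} over $F$ and let $n\to\infty$.
\end{proof}

\subsection{An exponential moment bound}
Let $\Sigma$ be a real positive definite $N\times N$ matrix. Let $F_\Sigma\in V_d$ be the centred Gaussian form with covariance $\Sigma$ in the monomial basis, and put $K_\Sigma(z):=\E|F_\Sigma(z)|^2$. We fix
\[
s:=\frac{1-1/d}{m!}.
\]
Note that $\int\chi_a\,d\nu$ is bounded uniformly in $a$, by \eqref{eq:tube}.

\begin{proposition}[\textbf{Exponential moments of linear statistics}]\label{prop:exp}
Suppose that $\Sigma\le e^{Ad}\,\mathrm{Id}$, and define
\[
X:=\sum_{j}\Big(d\,\chi_a(x_j)-\frac12\log K_\Sigma(x_j)\Big),
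\]
where the $x_j$ are the solutions of the Kostlan--Shub--Smale system $P$. Then
\[
\log\E e^{sX}\le\frac{d^{m+1}}{m!}\int\chi_a\,d\nu+\frac12\log\frac{\det\SK}{\det\Sigma}+O(d^m\log d).
\]
The implied constant depends only on $m$ and $A$.
\end{proposition}
\begin{proof}
The variable $X$ depends only on the directions $P_i/\|P_i\|$. It is therefore independent of the event $B$ that $\|P_i\|^2\le2N$ for all $i$, and $\Prob(B)\ge2^{-m}$. Hence $\E e^{sX}\le2^m\,\E[e^{sX}\mathbf 1_B]$. On $B$, Lemma~\ref{lem:height} gives
\[
X\le d^{m+1}\Big(\mathfrak c+\int\chi_a\,d\nu\Big)-W+O(d^m\log d),\qquad W:=d\,h(P)+\frac12\sum_j\log K_\Sigma(x_j).
\]
Take $F_\Sigma$ independent of $P$. By (R3) and Jensen's inequality,
\[
W\ge\E\big[\log|\Res(F_\Sigma,P)|\;\big|\;P\big].
\]
A second use of Jensen's inequality gives $\E e^{-sW}\le\E|\Res(F_\Sigma,P)|^{-s}$.

Let $R^2=\max\{e^{Ad},(m+1)^d\}$, so that $\Sigma$ and $\SK$ are at most $R^2\,\mathrm{Id}$. The density of $F_\Sigma$ is then at most $R^N(\det\Sigma)^{-1/2}$ times that of $RG_0$, with $G_0$ as in Theorem~\ref{thm:res}. The same holds for each $P_i$, with $\SK$ in place of $\Sigma$. By homogeneity and Theorem~\ref{thm:res} with $t=1-1/d$,
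\[
\E|\Res(F_\Sigma,P)|^{-s}\le\frac{R^{(m+1)(N-sd^m)}\,(2d)^{(m+1)d^m/m!}}{(\det\Sigma)^{1/2}(\det\SK)^{m/2}} .
\]
As $N-sd^m=O(d^{m-1})$ and $\log R=O(d)$, the numerator is $\exp(O(d^m\log d))$. By \eqref{eq:detK}, we have $s\,\mathfrak c\,d^{m+1}=\frac{m+1}2\log\det\SK+O(d^m\log d)$. Combining these estimates proves the proposition.
\end{proof}

\subsection{Choice of the auxiliary form}
For $t\in[0,1]$, define
\begin{equation}\label{eq:psi}
\Psi_t:=\frac{1-t}2\log|q|+\frac t2\log(1+p)-g(t),\qquad\psi_a:=\max_{a\le t\le1}\Psi_t ,
\end{equation}
where the first term of $\Psi_t$ is omitted when $t=1$. We have $\partial_t\Psi_t=g'(p)-g'(t)$, and $\Psi_t=0$ at $t=p$. Therefore $\psi_a$ is continuous, and
\begin{equation}\label{eq:psi2}
\psi_a=\Psi_a\quad\text{on }\{p\le a\},\qquad\psi_a=0\quad\text{on }\{p\ge a\}.
\end{equation}
Let $\Sigma_a$ be the covariance of the form obtained from \eqref{eq:harm} by replacing $w_\ell$ with $\widetilde w_\ell:=\min\{w_\ell,e^{-dg(a)}\}$.

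\begin{lemma}\label{lem:aux}
We have $\Sigma_a\le\SK$ and, uniformly in $a$ and $z$,
\begin{align}
\frac12\log\frac{\det\SK}{\det\Sigma_a}&=\frac{d^{m+1}}{m!}J(a)+O(d^m\log d),\label{eq:deta}\\
\frac12\log K_{\Sigma_a}(z)&\le d\,\psi_a(z)+O(\log d).\label{eq:Ka}
\end{align}
Moreover, on the event $\{\cN\ge\alpha d^m\}$,
\begin{equation}\label{eq:event}
\int(\chi_a-\psi_a)\,d\mu_P\ge\int\chi_a\,d\nu+(m+1)J(a).
\end{equation}
\end{lemma}
\begin{proof}
The first assertion is clear. The left side of \eqref{eq:deta} equals $\sum_\ell N_\ell\log(w_\ell/\widetilde w_\ell)$, so \eqref{eq:deta} follows from \eqref{eq:w} and \eqref{eq:sum}.

For real orthonormal $u,v$, the map $\theta\mapsto(Y_{\ell j}(u\cos\theta+v\sin\theta))_j$ is a vector-valued trigonometric polynomial of degree at most $\ell$. Its norm is $N_\ell^{1/2}$ on the real line. By the maximum principle, its norm at $\theta=i\varrho$ is at most $N_\ell^{1/2}e^{\ell\varrho}$. With \eqref{eq:polar}, this gives $\sum_j|Y_{\ell j}(z)|^2\le N_\ell(1+p)^\ell$, which extends to $p=1$ by continuity. Hence, by \eqref{eq:w},
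\[
K_{\Sigma_a}\le\sum_\ell\widetilde w_\ell^{\,2}N_\ell|q|^{d-\ell}(1+p)^\ell\le d^{O(1)}\max_{0\le t\le1}\exp\Big(2d\big[\Psi_t+g(t)-g(\max\{t,a\})\big]\Big).
\]
For $t\ge a$, the bracket is $\Psi_t\le\psi_a$. For $t\le a$ it is at most $\Psi_a$, because $\Psi_t+g(t)$ is nondecreasing in $t$. This proves \eqref{eq:Ka}.

Next, let $a<1$. By \eqref{eq:gid}, \eqref{eq:chi} and \eqref{eq:psi2},
\[
\chi_a-\psi_a=g(a)-a\,g'(\min\{p,a\}).
\]
This equals $g(a)$ on $\RP^m$ and is at least $g(a)-ag'(a)$ everywhere. On the event in question, the left side of \eqref{eq:event} is thus at least $g(a)-a(1-a^m)g'(a)$. On the other hand, \eqref{eq:tube} and two integrations by parts give
\begin{align*}
\int\chi_a\,d\nu&=g(a)-ag'(a)+\int_0^at^{m+1}g''(t)\,dt\\
&=g(a)-a(1-a^m)g'(a)-(m+1)J(a).
\end{align*}
This proves \eqref{eq:event} for $a<1$. Letting $a\to1$ in the last identity gives $\int\chi_1\,d\nu+(m+1)J(1)=g(1)$. For $a=1$ all the $x_j$ are real, so the left side of \eqref{eq:event} also equals $g(1)$.
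\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:exp} with $\Sigma=\Sigma_a$. By \eqref{eq:deta},
\[
\log\E e^{sX}\le\frac{d^{m+1}}{m!}\Big(\int\chi_a\,d\nu+J(a)\Big)+O(d^m\log d).
\]
By \eqref{eq:Ka} and \eqref{eq:event}, on the event $\{\cN\ge\alpha d^m\}$ we have
\[
sX\ge\frac{d^{m+1}}{m!}\Big(\int\chi_a\,d\nu+(m+1)J(a)\Big)-O(d^m\log d).
\]
Markov's inequality now gives
\[
\log\Prob(\cN\ge\alpha d^m)\le-\frac{m}{m!}J(a)\,d^{m+1}+O(d^m\log d).
\]
By \eqref{eq:gid}, this is the upper bound in \eqref{eq:main}.
\end{proof}

\section{Right tail: lower bound}\label{sec:lower}

We follow the barrier method of Nazarov and Sodin \cite{NS09}, which Gayet and Welschinger \cite{GW14} adapted to real algebraic hypersurfaces. Here the barrier must be global, and it may lose only a subexponential factor.
\begin{itemize}
\item In Lemma~\ref{lem:barrier}, we construct a system of degree $n$ whose $n^m$ solutions are all real and survive perturbations of size $e^{-o(d)}$.
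\smallskip
\item We then take $n\approx\alpha^{1/m}d$, and force $P$ to be close on $S^m$ to a multiple of this system.
\end{itemize}

\begin{lemma}[\textbf{A stable totally real system}]\label{lem:barrier}
There is $C_0=C_0(m)$ such that the following holds for all large $d$, with $\delta:=\exp(-C_0\sqrt{d\log d})$. For every $1\le n\le d$, there are $Q_1,\dots,Q_m\in V_n$ with $|Q_i|\le1$ on $S^m$ and the following property. If $f_1,\dots,f_m$ are continuous on $S^m$ and $|f_i-Q_i|\le\delta$ for all $i$, then their common zeros represent at least $n^m$ distinct points of $\RP^m$.
\end{lemma}
\begin{proof}
Let $b_{ij}$, for $1\le i\le m$ and $1\le j\le n$, be independent standard Gaussian vectors in $\R^{m+1}$, and put
\[
\widetilde Q_i(x):=\prod_{j=1}^n\langle b_{ij},x\rangle .
\]
For $\mathbf j=(j_1,\dots,j_m)\in\{1,\dots,n\}^m$, let $B_{\mathbf j}$ be the matrix with rows $b_{ij_i}$. Let $y_{\mathbf j}$ be a unit vector in its kernel, chosen as a measurable function of $B_{\mathbf j}$. Put $c_0=\E\log|\xi|$ and $\Lambda=\sqrt{d\log d}$. We claim that, with probability $1-O(1/d)$, the following hold for all $i$ and $\mathbf j$:
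\begin{itemize}
\item[(i)] $\sup_{S^m}|\widetilde Q_i|\le e^{nc_0+C\Lambda}$;
\item[(ii)] $\prod_{j\ne j_i}|\langle b_{ij},y_{\mathbf j}\rangle|\ge e^{nc_0-C\Lambda}$;
\item[(iii)] $\|b_{ij}\|\le d$ for all $j$, and $|\langle b_{ij},y_{\mathbf j}\rangle|\ge d^{-m-2}$ for all $j\ne j_i$;
\item[(iv)] the smallest of the $m$ singular values of $B_{\mathbf j}$ is at least $d^{-m-1}$.
\end{itemize}

To see this, let $t=\sqrt{(\log d)/d}$, so that $t\Lambda=\log d$. Since $\E|\xi|^{\pm t}\le e^{\pm c_0t+Ct^2}$, we have $(\E|\xi|^{\pm t})^k\le e^{\pm nc_0t}d^{O(1)}$ for $k\in\{n-1,n\}$. By \eqref{eq:sup},
\[
\sup|\widetilde Q_i|^2\le N\sup|\widetilde Q_i|^{2-t}\int_{S^m}|\widetilde Q_i|^t .
\]
Hence $\E\sup|\widetilde Q_i|^t\le N(\E|\xi|^t)^n$, and (i) follows from Markov's inequality. For fixed $\mathbf j$, the variables $\langle b_{ij},y_{\mathbf j}\rangle$ with $j\ne j_i$ are independent standard Gaussians. Markov's inequality with exponent $-t$ and a union bound give (ii), and a union bound gives (iii). Finally, the smallest singular value of $B_{\mathbf j}$ is at least $m^{-1/2}$ times the least distance from a row to the span of the other rows. Each such distance is the norm of a standard Gaussian vector in $\R^2$. So (iv) fails with probability $O(d^{-m-1})$ for each $\mathbf j$. This proves the claim.

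Fix a realisation satisfying (i)--(iv), and set $Q_i:=\widetilde Q_i/\sup_{S^m}|\widetilde Q_i|$. Let $\rho=d^{-2m-6}$, and let $B_{\mathbf j}^+$ be the pseudoinverse of $B_{\mathbf j}$. For $u\in[-\rho,\rho]^m$, put
\[
y(u):=y_{\mathbf j}+B_{\mathbf j}^+u,\qquad\hat y(u):=y(u)/\|y(u)\| .
\]
Then $\langle b_{ij_i},y(u)\rangle=u_i$. The vector $B_{\mathbf j}^+u$ is orthogonal to $y_{\mathbf j}$, and has norm at most $\sqrt m\,d^{-m-5}$ by (iv). Thus $1\le\|y(u)\|^n\le2$. By (iii), for $j\ne j_i$, the ratio $\langle b_{ij},y(u)\rangle/\langle b_{ij},y_{\mathbf j}\rangle$ is within $\sqrt m\,d^{-2}$ of $1$. The product of these ratios over $j\ne j_i$ therefore lies in $[\frac12,2]$.

It follows that $Q_i(\hat y(u))$ has constant and opposite signs on the two faces $u_i=\pm\rho$. By (i) and (ii), its modulus there is at least $\frac14\rho\,e^{-2C\Lambda}$, which exceeds $\delta$ if $C_0$ is large. So $f_i(\hat y(u))$ has the same signs on these faces. By the Poincar\'e--Miranda theorem, the $f_i$ have a common zero of the form $\hat y(u)$. At this zero, $|\langle b_{ij},\hat y(u)\rangle|\le\rho$ holds if and only if $j=j_i$. Different indices $\mathbf j$ therefore give different points of $\RP^m$.
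\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $a=\alpha^{1/m}$, and let $n$ be the least positive integer with $n\ge ad$ and $n\equiv d\pmod2$. Then $n\le\min\{d,ad+2\}$. Take $Q_i$ and $\delta$ from Lemma~\ref{lem:barrier}. On $S^m$, write $Q_i=\sum_{\ell,j}c^{(i)}_{\ell j}Y_{\ell j}$. Here $|c^{(i)}_{\ell j}|\le1$, and $c^{(i)}_{\ell j}=0$ for $\ell>n$. Let $\xi^{(i)}_{\ell j}$ be the coefficients of $P_i$ in \eqref{eq:harm}, and consider the event
\begin{equation}\label{eq:box}
\Big|\frac{w_\ell}{w_n}\,\xi^{(i)}_{\ell j}-c^{(i)}_{\ell j}\Big|\le\frac\delta N\qquad\text{for all }i,\ell,j .
\end{equation}
On this event, \eqref{eq:sup} gives $|P_i/w_n-Q_i|\le\delta$ on $S^m$. Hence $\cN\ge n^m\ge\alpha d^m$.

The conditions in \eqref{eq:box} are independent. If $\ell\le n$, then $w_n\le w_\ell$, and the condition confines $\xi^{(i)}_{\ell j}$ to a subinterval of $[-2,2]$ of length $2\delta w_n/(Nw_\ell)$. If $\ell>n$, the condition holds whenever $|\xi^{(i)}_{\ell j}|\le\delta/N$. Using \eqref{eq:w} and \eqref{eq:sum}, we conclude that
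\begin{align*}
\log\Prob(\cN\ge\alpha d^m)&\ge-m\sum_{\ell\le n}N_\ell\log\frac{w_\ell}{w_n}-mN\log\frac{CN}{\delta}\\
&\ge-\frac{m}{m!}\,J\Big(\frac nd\Big)\,d^{m+1}-O\big(d^{m+\frac12}\sqrt{\log d}\big).
\end{align*}
Finally, $J(n/d)-J(a)\le g(n/d)-g(a)=O(d^{-1}\log d)$. This completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\section{Conditional distribution of the solutions}\label{sec:shape}

In this section, we prove Theorem~\ref{thm:shape} by perturbing the potential $\psi_a$ in Proposition~\ref{prop:exp}. This is the variational argument for equidistribution of \cite{SUZ97}, in the form given in \cite{BB10}.

Let $u:\CP^m\to\R$ be continuous and invariant under complex conjugation. Let $\mathsf G_d(u)$ be the Gram matrix of the monomials of degree $d$ for the Hermitian norm $(\int|F|^2e^{-2du}\,d\nu)^{1/2}$. This matrix is real, and $\mathsf G_d(0)^{-1}=N\SK$. Consequently, $\mathsf G_d(u)^{-1}\le e^{Ad}\,\mathrm{Id}$ for some $A=A(m,u)$. The function $K_{\mathsf G_d(u)^{-1}}$ is the Bergman function of this norm. We use three facts from Berman and Boucksom \cite{BB10}, namely the Bernstein--Markov property of smooth volume forms and their Theorems A and B.
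\begin{itemize}
\item[(B1)] We have $\frac1{2d}\log K_{\mathsf G_d(u)^{-1}}\le u+o(1)$, uniformly on $\CP^m$.
\item[(B2)] The following limit exists:
\[
\mathcal E(u):=\lim_{d\to\infty}\frac1{2dN}\log\frac{\det\mathsf G_d(0)}{\det\mathsf G_d(u)} .
\]
\item[(B3)] Suppose that $U(z)=u([z])+\log\|z\|$ is plurisubharmonic on $\C^{m+1}\setminus\{0\}$. Then, for continuous $f$,
\[
\mathcal E(u+\tau f)=\mathcal E(u)+\tau\int f\,d\MA(U)+o(\tau)\qquad(\tau\to0).
\]
Here $\MA(U)=(dd^cU)^m$ is the Monge--Amp\`ere probability measure on $\CP^m$, normalised so that $\MA(\log\|z\|)=\nu$.
\end{itemize}

\begin{lemma}\label{lem:MA}
Let $a=\alpha^{1/m}$. The function $U_a=\psi_a+\log\|z\|$ is plurisubharmonic, and $\MA(U_a)=\mu_\alpha$. Moreover, $\mathcal E(\psi_a)\ge-J(a)$.
\end{lemma}
\begin{proof}
Let $L(z)=\|z\|\sqrt{1+p([z])}$ be the Lie norm. At $z=u\cos\theta+iv\sin\theta$, it equals $\cos\theta+\sin\theta$. Averaging over rotations of the plane spanned by $u$ and $v$ shows that $\log L(z)$ differs from $\int_{S^m}\log|\sum_ib_iz_i|\,db$ by a constant. So $\log L$ is plurisubharmonic.

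It is classical that $\MA(\log L)=\sigma$, cf.\ \cite{Lu85}, and we recall the reason. On $\{0<p<1\}$, the function $\log L$ is smooth and harmonic along the complexified real lines, since $L(\lambda u+\mu v)=\max|\lambda\pm i\mu|$. Hence its Monge--Amp\`ere measure vanishes there. The measure does not charge the pluripolar set $\{q=0\}$, and it is orthogonally invariant, so it equals $\sigma$.

By \eqref{eq:psi},
\[
U_a(z)=\max_{a\le t\le1}\Big\{t\log L(z)+\frac{1-t}2\log|q(z)|-g(t)\Big\}.
\]
This is a continuous supremum of plurisubharmonic functions, so it is plurisubharmonic. On $\{p<a\}$, it differs from $a\log L$ by a pluriharmonic function, and therefore $\MA(U_a)=a^m\sigma$ there. On $\{p>a\}$ it equals $\log\|z\|$, and $\MA(U_a)=\nu$ there. By \eqref{eq:tube}, these two parts have total mass one. Hence $\MA(U_a)=\mu_\alpha$.

Finally, \eqref{eq:Ka} gives
\[
\operatorname{Tr}\big(\Sigma_a\mathsf G_d(\psi_a)\big)=\int K_{\Sigma_a}e^{-2d\psi_a}\,d\nu\le d^{O(1)}.
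\]
By the inequality of arithmetic and geometric means, $\det\Sigma_a\det\mathsf G_d(\psi_a)\le d^{O(N)}$. Together with \eqref{eq:deta}, this yields $\mathcal E(\psi_a)\ge-J(a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Both $\mu_P$ and $\mu_\alpha$ are invariant under conjugation, so we may assume that $f$ is too. Since $f$ can be replaced by $-f$, it suffices to consider the event
\[
E:=\Big\{\cN\ge\alpha d^m,\quad\int f\,d\mu_P>\int f\,d\mu_\alpha+\epsilon\Big\}.
\]
By (B3) and Lemma~\ref{lem:MA}, we can fix $\tau>0$ so small that
\[
-\mathcal E(\psi_a-\tau f)\le J(a)+\tau\int f\,d\mu_\alpha+\frac{\tau\epsilon}2 .
\]
Apply Proposition~\ref{prop:exp} with $\Sigma=\mathsf G_d(\psi_a-\tau f)^{-1}$. By (B2),
\[
\log\E e^{sX}\le\frac{d^{m+1}}{m!}\Big(\int\chi_a\,d\nu+J(a)+\tau\int f\,d\mu_\alpha+\frac{\tau\epsilon}2+o(1)\Big).
\]
By (B1) and \eqref{eq:event}, on $E$ we have
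\[
sX\ge\frac{d^{m+1}}{m!}\Big(\int\chi_a\,d\nu+(m+1)J(a)+\tau\int f\,d\mu_\alpha+\tau\epsilon-o(1)\Big).
\]
Markov's inequality gives
\[
\limsup_{d\to\infty}\frac{\log\Prob(E)}{d^{m+1}}\le-I_m(\alpha)-\frac{\tau\epsilon}{2\,m!}.
\]
Dividing $\Prob(E)$ by $\Prob(\cN\ge\alpha d^m)$ and using the lower bound in Theorem~\ref{thm:main}, we obtain the theorem.
\end{proof}

\end{document}
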